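\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\eps{\varepsilon}
\def\cK{\mathcal{K}}
\def\cF{\mathcal{F}}
\def\cP{\mathcal{P}}
\def\cA{\mathcal{A}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{On automatic continuity for groups of measure-preserving homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for a closed manifold of dimension at least three, every homomorphism from the group of measure-preserving homeomorphisms with zero mass flow to a separable topological group is continuous. We deduce that the full group of measure-preserving homeomorphisms of a closed orientable manifold has this property exactly when the dimension is at least three and the first Betti number vanishes.
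\end{abstract}

\section{Introduction}

Let $M$ be a closed connected smooth manifold of dimension $n\geqslant 2$. Let $\mu$ be a \emph{good measure} on $M$, that is, a finite Borel measure which has no atoms and is positive on non-empty open sets. We write $\Homeo(M,\mu)$ for the group of $\mu$-preserving homeomorphisms with the uniform topology, and $\Homeo_0(M,\mu)$ for its identity component. The kernel of the mass-flow homomorphism \cite{F} is denoted by $\cK(M,\mu)\subset\Homeo_0(M,\mu)$. On a symplectic surface this kernel is the group of Hamiltonian homeomorphisms.

We ask to what extent the topology of these groups is dictated by their algebra.

\begin{definition}
A topological group has \emph{automatic continuity} if every abstract homomorphism from it to a separable topological group is continuous.
\end{definition}

Automatic continuity is known when only one of the two structures on $M$ is preserved. For the group of all homeomorphisms it was proved by Rosendal and Solecki for the circle \cite{RS}, by Rosendal for surfaces \cite{R}, and by Mann for all compact manifolds \cite{M}. For the group of all measure-preserving transformations it was proved by Ben Yaacov, Berenstein and Melleray \cite{BBM}, building on work of Kittrell and Tsankov \cite{KT}. Neither method applies to $\Homeo(M,\mu)$. The first conjugates a ball of definite size into an arbitrarily small one, and the second cuts and pastes along measurable sets.

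In dimension two the property is in fact false. After the resolution of the simplicity conjecture \cite{CHS}, Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith constructed discontinuous homomorphisms $\Homeo_0(S^2,\mu)\to\R$ \cite{CHMSS}. For $n\geqslant 3$ the group $\cK(M,\mu)$ is simple by Fathi's theorem \cite{F}, so it has no such homomorphisms to abelian groups. Whether it has discontinuous homomorphisms to other separable groups has, as far as we know, remained open for every manifold. Our main result settles this question.

\begin{theorem}\label{thm:main}
If $n\geqslant 3$, then $\cK(M,\mu)$ has automatic continuity.
\end{theorem}

Together with \cite{CHMSS} this gives a complete answer for the full group on orientable manifolds.

\begin{corollary}\label{cor:class}
Suppose that $n\geqslant 3$ or that $M$ is orientable. Then $\Homeo(M,\mu)$ has automatic continuity if and only if $n\geqslant 3$ and $H_1(M;\R)=0$.
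\end{corollary}

For instance, the volume-preserving homeomorphism group of $S^n$ has automatic continuity for every $n\geqslant3$, although that of $S^2$ does not. We also record the usual consequences.

\begin{corollary}\label{cor:conseq}
Let $n\geqslant3$. Every action of $\cK(M,\mu)$ by homeomorphisms of a compact metrizable space is continuous, and every unitary representation on a separable Hilbert space is strongly continuous. The group has a unique Polish group topology and no proper subgroup of countable index.
\end{corollary}

\subsection{Length functions and Sikorav's trick}

A \emph{length function} on a group is a function $\ell$ with values in $[0,\infty)$ such that $\ell(1)=0$, $\ell(g^{-1})=\ell(g)$ and $\ell(gh)\leqslant\ell(g)+\ell(h)$. We call it \emph{separable} if the pseudo-metric $\ell(g^{-1}h)$ is separable. Separability passes to subgroups, to finite sums, and to the conjugates $\ell^a(g)=\ell(aga^{-1})$.

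A group has automatic continuity if and only if all its separable length functions are continuous. Indeed, a separable length function gives an isometric action on a separable metric space, and the isometry group of such a space is separable. Conversely, the topology of any topological group is generated by continuous length functions (Birkhoff--Kakutani).

Let $\lambda$ be the Lebesgue measure. For $X\subset\R^n$, let $G(X)$ be the group of $\lambda$-preserving homeomorphisms of $\R^n$ whose support is a compact subset of $X$. Theorem \ref{thm:main} will follow from a local statement.

\begin{theorem}\label{thm:local}
Let $n\geqslant3$, let $O\subset\R^n$ be an open cube and let $Q\subset O$ be a closed cube. Every separable length function on $G(O)$ is continuous on $G(Q)$.
\end{theorem}

Our approach resembles Buhovsky's use \cite{Bu} of an idea of Sikorav \cite{Si} in Hofer geometry; see also \cite{BFPS}. There, maps supported in many disjoint small discs are rearranged by commutators with maps that displace all the discs simultaneously. The price is a fixed multiple of the norm of the displacing maps, whatever the number and the complexity of the pieces. The construction is then repeated along a sequence of rapidly decreasing scales.

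We also use displacement at many scales, with Hofer's norm replaced by an arbitrary separable length function. Such a function need not be conjugation-invariant, and no displacing map is known in advance to be short. We overcome both difficulties by assembling the pieces of all scales into finitely many \emph{fixed} homeomorphisms. Only finitely many conjugates of $\ell$ then occur, and separability produces a displacing map which is short for all of them (Lemma \ref{lemma:central}). The commutator identity we use is that of Eliashberg and Polterovich \cite{EP}, and the diagonal argument is related to those of \cite{RS,R,M}.

This controls the homeomorphisms that move a set of small measure (Proposition \ref{prop:small}). Such a set may well be dense, which is why infinitely many scales are needed for a single homeomorphism. The theorem of \cite{BBM} then takes care of the rest of the measure.

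\subsection{Results used in the proofs}

On a manifold with boundary, a good measure is also required to vanish on the boundary. We rely on the following published results.

\begin{enumerate}
\item[(OU)] \emph{(Oxtoby--Ulam \cite{OU}; see also \cite{F}.)} Two good measures of equal mass on a compact connected manifold are carried to one another by a homeomorphism fixing the boundary pointwise.
\item[(F)] \emph{(Fathi \cite{F}.)} The subgroup $\Homeo_0(M,\mu)$ is open. The mass flow is a continuous homomorphism from it onto $H_1(M;\R)/\Gamma$, where $\Gamma$ is discrete, and it vanishes on homeomorphisms supported in a ball. If $n\geqslant3$, then $\cK(M,\mu)$ is simple, and $G(U)$ is perfect for an open round ball $U\subset\R^n$.
\item[(EK)] \emph{(Edwards--Kirby \cite[Theorem 5.1]{EK}.)} Let $C\subset U\subset\R^n$ with $C$ compact and $U$ open, and let $D\subset\R^n$ be closed. Let $g_m\to\id$ be homeomorphisms of $\R^n$ equal to the identity on a fixed neighbourhood of $D$. Then for large $m$ there are homeomorphisms $\psi_m\to\id$, compactly supported in $U$, with $\psi_m=g_m$ on $C$ and $\psi_m=\id$ on $D$.
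\item[(BBM)] \emph{(\cite{BBM}.)} The group $\Aut(X)$ of measure-preserving automorphisms of a standard atomless finite measure space, with the weak topology, has automatic continuity.
\item[(P)] \emph{(Pettis; see \cite{K}.)} If $A$ is a non-meagre analytic subset of a Polish group, then $A^{-1}A$ is a neighbourhood of the identity.
\end{enumerate}

\subsection{Notation and preliminary remarks}\label{sec:notation}

In this subsection $n\geqslant3$. We write $[a,b]=aba^{-1}b^{-1}$ and $\|g\|=\max|g(x)-x|$. For compact $X$ the group $G(X)$ is Polish.

A \emph{box} is a product of non-degenerate closed intervals. A \emph{box family} is a finite union of pairwise disjoint boxes, and its \emph{mesh} is the largest of their diameters. A compact set is \emph{thin} if it lies in $C^n$ for some compact nowhere dense $C\subset\R$. A thin set has arbitrarily small neighbourhoods which are box families of arbitrarily small mesh.

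A \emph{smooth ball} is a smoothly embedded closed $n$-ball. A \emph{cell} is the image of a closed round ball under an element of $G(\R^n)$. We use three standard facts.

\begin{enumerate}
\item[(B)] A connected open set $U$ contains disjoint smooth balls of any finitely many prescribed volumes with sum less than $\lambda(U)$. Two such collections with the same volumes are carried to one another by an element of $G(U)$. This follows from the disc theorem and (OU). In particular, smooth balls are cells.
\item[(C)] Let $C\subset V$ be compact $n$-dimensional submanifolds of $\R^n$ such that the closure $Y$ of $V\setminus C$ is a connected manifold. If a homeomorphism $\varphi$ is supported in $V$ and preserves measure on $C$, then some element of $G(V)$ agrees with $\varphi$ on $C$. To see this, apply (OU) on $Y$ to $\lambda$ and $\varphi^*\lambda$.
\item[(A)] A smooth isotopy of a finite system of disjoint compact arcs extends to a volume-preserving ambient isotopy, supported in any given neighbourhood of the closure of the trace of the moving part. Indeed, in codimension at least two any vector field along the arcs is the restriction of a field $\xi$ with $\iota_\xi\mathrm{vol}=d\beta$, where $\beta$ is supported near the arcs.
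\end{enumerate}

\begin{lemma}\label{lemma:move}
Let $V\subset U$ be connected open sets, and let $B\subset U$ be a finite disjoint union of cells with $\lambda(B)<\lambda(V)$. Then $g(B)\subset V$ for some $g\in G(U)$.
\end{lemma}

\begin{proof}
Let $B_i$ be the cells. Choose disjoint connected open sets $U_i$ with $B_i\subset U_i\subset U$. Choose smooth balls $D_i\subset U_i$ with $\lambda(D_i)>\lambda(B_i)$ and $\sum\lambda(D_i)<\lambda(V)$. In measure-preserving coordinates in which $B_i$ is round, (B) gives an element of $G(U_i)$ taking $B_i$ into $\Int D_i$. Applying (B) again, move all the $D_i$ into $V$.
\end{proof}

\section{Proofs}

Except in Section \ref{sec:global}, we fix $n\geqslant3$, cubes $Q\subset O$ as in Theorem \ref{thm:local}, and a separable length function $\ell$ on $G(O)$. We also fix closed cubes $Q_1,Q_2$ with $Q\subset\Int Q_1$, $Q_1\subset\Int Q_2$ and $Q_2\subset O$.

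The following lemma plays the part that Sikorav's lemma plays in \cite{Bu}. It is proved in Section \ref{sec:central}.

\begin{lemma}\label{lemma:central}
Let $U_1,U_2,\ldots\subset Q_2$ be pairwise disjoint open sets with finitely many components each, such that the largest diameter of a component of $U_j$ tends to $0$. Let $B_j\subset U_j$ be a finite disjoint union of cells with
\[ \lambda(B_j\cap U)\leqslant 4^{-j}\lambda(U)\quad\text{for every component $U$ of $U_j$,} \]
and let $f_j\in G(B_j)$. Then
\[ \lim_{p\to\infty}\ell\Big(\prod_{j\geqslant p}f_j\Big)=0. \]
\end{lemma}

The infinite products converge uniformly, by the assumption on diameters. From the lemma we will deduce our main estimate.

\begin{proposition}\label{prop:small}
For every $r>0$ there are $\rho,\eps>0$ with the following property. If $N\subset\Int Q_1$ is a box family of mesh less than $\rho$, and $e\in G(N)$ satisfies $\lambda\{e\neq\id\}<\eps$, then $\ell(e)<r$.
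\end{proposition}

We also need two lemmas of a classical nature, proved in Section \ref{sec:classical}. The second is a form of a theorem of Oxtoby and White; see \cite{AE}.

\begin{lemma}\label{lemma:frag}
For every $\rho>0$ there are box families $N^1,\ldots,N^{2^n}\subset\Int Q_1$ of mesh less than $\rho$ with the following property. If $g_m\to\id$ in $G(Q)$, then for large $m$ we can write $g_m=g_m^1\cdots g_m^{2^n}$, where $g_m^i\to\id$ in $G(N^i)$.
\end{lemma}

\begin{lemma}\label{lemma:lusin}
For a box $P$, $T\in\Aut(P)$ and $\delta>0$, there is $h\in G(P)$ with $\lambda\{h\neq T\}<\delta$.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:local}}

Fix $r>0$ and take $\rho,\eps$ from Proposition \ref{prop:small}. Let $N\subset\Int Q_1$ be a box family of mesh less than $\rho$, and let $g_m\to\id$ in $G(N)$. We show that $\ell(g_m)<2r$ for large $m$. By Lemma \ref{lemma:frag}, every sequence converging to the identity in $G(Q)$ then satisfies $\limsup\ell\leqslant 2^{n+1}r$. Since $r$ is arbitrary, this proves the theorem.

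Let $\cA\supset G(N)$ be the product of the groups $\Aut(P)$ over the boxes $P$ of $N$. The metric $d(S,T)=\lambda\{S\neq T\}$ on $\cA$ is bi-invariant. Therefore
\[ \tilde\ell(T)=\inf_{h\in G(N)}\Big(\ell(h)+\frac r\eps\,d(h,T)\Big) \]
is a length function on $\cA$. For $h\in G(N)$ we have $\tilde\ell(h)\leqslant\ell(h)$ and $\tilde\ell(h^{-1}T)\leqslant\frac r\eps d(h,T)$. So $G(N)$ is $\tilde\ell$-separable, and it is $\tilde\ell$-dense in $\cA$ by Lemma \ref{lemma:lusin}. Thus $\tilde\ell$ is separable.

By (BBM), $\tilde\ell$ is weakly continuous on each of the finitely many factors of $\cA$. Uniform convergence implies weak convergence, so $\tilde\ell(g_m)\to0$. Hence for large $m$ there is $h\in G(N)$ with $\ell(h)<r$ and $d(h,g_m)<\eps$. Proposition \ref{prop:small} gives $\ell(h^{-1}g_m)<r$, and so $\ell(g_m)<2r$.

\subsection{Proof of Theorem \ref{thm:main} and its corollaries}\label{sec:global}

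Write $\cK=\cK(M,\mu)$. By (F) it is a closed subgroup of $\Homeo(M,\mu)$, and hence is Polish. By (OU), $\mu$ is homeomorphic to a smooth density. So some open cube $O$ embeds in $M$ preserving measure, and we regard $G(O)$ as a subgroup of $\cK$.

Take closed cubes $Q'\subset\Int Q$ and $Q\subset O$. Choose a dense sequence $(g_i)$ in $\cK$, and put $G_i=g_iG(Q)g_i^{-1}$. Every conjugate of $G(Q')$ lies in some $G_i$. Since $\cK$ is simple, it is the union of the images of the countably many multiplication maps
\[ \pi_I: G_{i_1}\times\cdots\times G_{i_k}\to\cK,\qquad I=(i_1,\ldots,i_k). \]

Let $\ell$ be a separable length function on $\cK$. By Theorem \ref{thm:local}, $\ell$ and all its conjugates are continuous on each $G_i$. We have
\[ (h_1\cdots h_k)^{-1}h_1'\cdots h_k'=\prod_{j=1}^k c_j^{-1}(h_j^{-1}h_j')c_j,\qquad c_j=h_{j+1}\cdots h_k. \]
Fixing the $h_j$ and letting $h_j'\to h_j$, we see that $\ell\circ\pi_I$ is continuous. Hence for $r>0$ the set $\{\ell<r\}$ is a countable union of continuous images of open subsets of Polish spaces, so it is analytic. Countably many of its translates cover $\cK$, so it is not meagre. By (P), the set $\{\ell<2r\}$ is a neighbourhood of the identity. Thus $\ell$ is continuous, which proves Theorem \ref{thm:main}.

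\begin{proof}[Proof of Corollary \ref{cor:class}]
If $n\geqslant3$ and $H_1(M;\R)=0$, then $\cK$ is open in $\Homeo(M,\mu)$, and Theorem \ref{thm:main} applies.

In the remaining cases there is a discontinuous homomorphism $\chi:\Homeo_0(M,\mu)\to\R$. For $M=S^2$ this is the result of \cite{CHMSS}. Otherwise $H_1(M;\R)\neq0$, and we compose the mass flow with a discontinuous homomorphism $H_1(M;\R)/\Gamma\to\R$. The composition is discontinuous because the mass flow is an open map.

Let $\Lambda=\Homeo(M,\mu)/\Homeo_0(M,\mu)$, a countable group. Choose coset representatives $s(c)$, $c\in\Lambda$, with $s(1)=\id$. The action
\[ g\cdot(c,x)=\big(gc,\;x+\chi(s(gc)^{-1}g\,s(c))\big) \]
on $\Lambda\times\R$ defines a homomorphism to the separable group $\R^\Lambda\rtimes\Lambda$. It is discontinuous, since $g\in\Homeo_0(M,\mu)$ translates $\{1\}\times\R$ by $\chi(g)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conseq}]
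The homeomorphism group of a compact metrizable space and the unitary group of a separable Hilbert space are separable. This gives the first two assertions. Uniqueness of the Polish topology follows from the open mapping theorem. A subgroup of countable index is open, by continuity of the action on its cosets. Finally, $\cK$ is connected, because it is simple and contains non-trivial flows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:small}}

We use two further lemmas, which are proved in the next two subsections. The first is the special case of the proposition in which the support consists of finitely many cells.

\begin{lemma}\label{lemma:cells}
For every $r>0$ there are $\rho,\eps>0$ such that $\ell(x)<r$ whenever $x\in G(B)$ and $B\subset Q_1$ is a finite disjoint union of cells of diameter less than $\rho$ with $\lambda(B)<\eps$.
\end{lemma}

The second allows us to pass from one scale to the next with a bounded number of cells.

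\begin{lemma}\label{lemma:five}
Let $P$ be a box, let $K\subset\Int P$ be a thin compact set, and let $N\subset\Int P$ be an open neighbourhood of $K$. Suppose that $e\in G(\Int P)$ fixes $K$ pointwise. Then $e$ has a factorization $f_1\cdots f_5e'$, and also a factorization $e'f_1\cdots f_5$, in which $e'\in G(N)$ and each $f_i$ is supported in a cell contained in $(\Int P)\setminus K$.
\end{lemma}

Take $\rho,\eps$ from Lemma \ref{lemma:cells} applied with $r/40$, and let $N$ and $e$ be as in the proposition. Enlarge $N$ slightly to a box family $N_0\subset Q_1$ of mesh less than $\rho$ with $N\subset\Int N_0$. Let $K$ be the set of fixed points of $e$ in $N\cap C^n$, where $C\subset\R$ is compact and nowhere dense. If the enlargement is small and $C^n$ fills enough of $N$, then
\begin{equation}\label{eq:gap}
\lambda(N_0\setminus K)<\eps.
\end{equation}

We construct nested box families $N_j$ with $K\subset\Int N_j$, and elements $e_j\in G(\Int N_j)$ fixing $K$ pointwise. Start with $e_0=e$. At step $j\geqslant0$ choose $N_{j+1}\subset\Int N_j$ so close to $K$ that:
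\begin{itemize}
\item[(a)] its mesh is less than $2^{-j}$;
\item[(b)] if $j\geqslant1$, it is disjoint from all the cells produced at step $j-1$;
\item[(c)] for every box $P$ of $N_j$,
\[ \lambda\big((P\cap N_{j+1})\setminus K\big)\leqslant4^{-j-1}\lambda(P\setminus N_{j+1}). \]
\end{itemize}
Condition (b) can be met because those cells avoid $K$. In (c), as $N_{j+1}$ shrinks to $K$, the left side tends to $0$, while $\lambda(P\setminus N_{j+1})$ tends to $\lambda(P\setminus K)>0$.

Now apply Lemma \ref{lemma:five} in every box of $N_j$, using the first factorization for even $j$ and the second for odd $j$. We obtain $e_{j+1}\in G(\Int N_{j+1})$ and $x_j=f_{j,1}\cdots f_{j,5}$ such that
\[ e_j=x_je_{j+1}\quad(j\text{ even}),\qquad e_j=e_{j+1}x_j\quad(j\text{ odd}). \]
Each $f_{j,i}$ is supported in a set $B_{j,i}\subset N_j\setminus K$ consisting of one cell in each box of $N_j$. In particular $e_{j+1}$ fixes $K$, and the induction continues.

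For every $m$ we have
\[ e=x_0x_2\cdots x_{2m-2}\;e_{2m}\;x_{2m-1}\cdots x_3x_1, \]
and $e_{2m}\to\id$ by (a). By (b), $B_{j,i}\subset N_j\setminus N_{j+2}$. So factors whose indices $j$ are distinct and of the same parity have disjoint supports. Passing to the limit and regrouping, we find that $e$ is a product of the twenty homeomorphisms
\[ F_{c,i}=\prod_{j\equiv c\ (\mathrm{mod}\ 4)}f_{j,i},\qquad 0\leqslant c\leqslant3,\quad 1\leqslant i\leqslant5. \]

Fix $c$ and $i$. For $j\geqslant1$ with $j\equiv c$, put $U_j=(\Int N_{j-1})\setminus N_{j+2}$. These sets are pairwise disjoint, and $B_{j,i}\subset U_j$. The components of $U_j$ are the sets $U=(\Int P)\setminus N_{j+2}$, where $P$ is a box of $N_{j-1}$. By (c),
\[ \lambda(B_{j,i}\cap U)\leqslant\lambda\big((P\cap N_j)\setminus K\big)\leqslant4^{-j}\lambda(P\setminus N_j)\leqslant4^{-j}\lambda(U). \]
After renumbering, Lemma \ref{lemma:central} applies. So for large $p$, the product of the factors of $F_{c,i}$ with $j\geqslant p$ has length less than $r/40$.

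The product of the remaining factors is supported in a finite disjoint union of cells in $N_0\setminus K$. These cells have diameter less than $\rho$, and total measure less than $\eps$ by \eqref{eq:gap}. By Lemma \ref{lemma:cells} this product also has length less than $r/40$. Hence $\ell(F_{c,i})<r/20$ and $\ell(e)<r$.

\subsection{Proof of Lemma \ref{lemma:cells}}

Put $r'=r/(3\cdot2^n)$. The Polish group $G(Q_2)$ is covered by countably many sets of $\ell$-diameter less than $r'$, and one of them is somewhere dense. Translating it, we find $\eta>0$ such that every $y\in G(Q_2)$ with $\|y\|<\eta$ is a uniform limit of elements $w\in G(Q_2)$ with $\ell(w)<r'$.

Cover $Q_1$ by the interiors of $2^n$ box families in $Q_2$ of mesh less than $\eta$. Let $\rho$ be a Lebesgue number of the resulting cover by open boxes. An element $x$ as in the lemma is then a product of $2^n$ elements, each supported in cells lying in the interior of a single family. So it suffices to fix one family $N$ and find $\eps$ such that $\ell(x)<3r'$ whenever the cells lie in $\Int N$ and have total measure less than $\eps$.

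In each box $P$ of $N$ choose pairwise disjoint open round balls $S_{P,1},S_{P,2},\ldots$, and put $U_j=\bigcup_PS_{P,j}$. Suppose that no $\eps$ works. Then there are finite disjoint unions of cells $B_j\subset\Int N$, and elements $x_j\in G(B_j)$, with
\[ \ell(x_j)\geqslant3r',\qquad\lambda(B_j)<4^{-j}\min_P\lambda(S_{P,j}). \]
Lemma \ref{lemma:move} gives $y_j\in G(N)$ with $y_j(B_j)\subset U_j$. This is an open condition, and $\|y_j\|<\eta$. So we can find $w_j$ with $w_j(B_j)\subset U_j$ and $\ell(w_j)<r'$.

Lemma \ref{lemma:central} applies to $f_j=w_jx_jw_j^{-1}$. Each $f_j$ is the quotient of two consecutive tails of the infinite product, so $\ell(f_j)\to0$. Thus $\ell(x_j)\leqslant2r'+\ell(f_j)<3r'$ for large $j$, a contradiction.

\subsection{Proof of Lemma \ref{lemma:five}}\label{sec:five}

Shrinking $N$, we may assume that it is the interior of a box family in $\Int P$. Let $G_K$ be the group of elements of $G(\Int P)$ fixing $K$ pointwise. Let $\cF\subset G_K$ be the set of elements supported in a cell in $(\Int P)\setminus K$. The set $\cF$ is invariant under inversion and under conjugation by $G_K$. So it is enough to write $e$ as a word in five elements of $\cF$ and any number of elements of $G_K\cap G(N)$. The latter can then be moved to either end.

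We recognize elements of $\cF$ by the following criterion:
\begin{equation}\label{eq:crit}
\text{if $f\in G_K$ and $K\cup\partial P$ lies in one component of $P\setminus\supp f$, then $f\in\cF$.}
\end{equation}
Indeed, cover $K$ by the interiors of finitely many disjoint boxes in that component. Join them to $\partial P$ by disjoint smooth arcs in the same component. Together with $S^n\setminus\Int P$, the boxes and arcs have a thin regular neighbourhood in $S^n=\R^n\cup\{\infty\}$ which is a smooth ball. The closure of its complement is a smooth ball in $(\Int P)\setminus K$ containing $\supp f$.

\medskip\noindent\emph{Step 1. Making $e$ the identity near $K$.}
Since $e$ fixes $K$, there is a box family $W\subset N$ with $K\subset\Int W$ such that $e(W\cap N')\subset N'$ for every component $N'$ of $N$. For each $N'$ choose a box $V\subset N'$ whose interior contains $(W\cap N')\cup e(W\cap N')$. Choose a homeomorphism $c:\R^n\to\Int V$ which is the identity on that compact set.

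The map $cec^{-1}$ extends by the identity to a homeomorphism supported in $V$, and it agrees with $e$ on $W\cap N'$. Correcting these maps by (C), we obtain $u\in G_K\cap G(N)$ with $u=e$ on $W$. Thus $e_1=u^{-1}e$ is the identity on $W$.

\medskip\noindent\emph{Step 2. Arcs and their neighbourhoods.}
Choose a box $P'\subset\Int P$ whose interior contains $W$ and $\supp e_1$. Inside each box $W_i$ of $W$ choose a smooth ball $H_i\subset\Int W_i$ with $K\cap W_i\subset\Int H_i$. Put $H=\bigcup H_i$ and $X=(\Int P')\setminus H$. Choose disjoint smooth arcs $A_i$ from $\partial H_i$ to the interior of a face of $P'$, transverse at their ends and otherwise contained in $X$.

Shrink each $A_i$ along itself into $\Int W_i$, keeping it fixed near $H_i$. By (A) this is realized by some $\sigma\in G(\Int P)$, supported near the arcs and away from $H$. The balls $H_i$ can be joined to $\partial P$ by other arcs which miss the $A_i$. Taking the support of $\sigma$ thin enough, we get $\sigma\in\cF$ by \eqref{eq:crit}.

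Now choose disjoint regular neighbourhoods $B_i$ of $H_i\cup A_i$ in $P'$, so thin that
\begin{equation}\label{eq:retract}
\sigma(B_i)\subset\Int W_i.
\end{equation}
Write $B_i^\circ$ for the interior of $B_i$ relative to $P'$. The set $B_i$ is a ball meeting $\partial P'$ in a disc, so $(P',B_i)$ is homeomorphic to a cube together with its lower half.

The arc $e_1(A_i)$ need not be smooth. However, it coincides with $A_i$ near both ends, and its interior lies in the open set $e_1((\Int B_i)\setminus H_i)$. Choose a smooth embedded arc $\alpha_i$ whose interior lies in the same open set and which coincides with $A_i$ near both ends. The $\alpha_i$ are pairwise disjoint.

\medskip\noindent\emph{Step 3. There is a product $g$ of two elements of $\cF\cap G(X)$ with $g(A_i)=\alpha_i$ for all $i$.}
All isotopies in this step take place in $X$ and are stationary near the ends of the arcs. Put $A=\bigcup A_i$ and $\alpha=\bigcup\alpha_i$.

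Since $X$ is simply connected, $A$ and $\alpha$ are homotopic. For $n\geqslant4$ a generic homotopy is an isotopy. For $n=3$ it involves finitely many crossing changes, and each can be replaced by an isotopy using the light bulb trick. Namely, slide one strand along the arc containing the other, pass it over the ball $H_i$ at the end of that arc, and slide it back. For a self-crossing, slide the strand farther from $H_i$. So $A$ is isotopic to $\alpha$.

Choose two disjoint systems of smooth arcs $\Theta$ and $\Theta'$, each joining every $H_i$ to $\partial P$, and both disjoint from $A\cup\alpha$. We claim that $A$ can be carried to $\alpha$ in two stages, the first avoiding $\Theta'$ and the second avoiding $\Theta$. For $n\geqslant4$ a generic isotopy already avoids $\Theta$.

For $n=3$ we use finger moves, in the spirit of the three-dimensional argument of \cite{BIP}. A generic isotopy $A_t$ crosses $\Theta$ finitely many times. Let $t^-<t^+$ be times just before and just after the first crossing. There is an ambient isotopy supported away from $\Theta$ whose time-one map $k$ takes $A$ to $A_{t^-}$. Up to isotopy avoiding $\Theta$, the system $A_{t^+}$ is obtained from $A_{t^-}$ by a finger move across $\Theta$ along a short arc $\beta$. Hence $k^{-1}(A_{t^+})$ is obtained from $A$ by a finger move along $k^{-1}(\beta)$.

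Perturb this guiding arc to miss $\Theta'$, and make the finger thin. The move then avoids $\Theta'$, and its result is still isotopic to $A_{t^+}$ in the complement of $\Theta$. So it is joined to $\alpha$ by an isotopy with one crossing fewer. Induction proves the claim.

By (A), the two stages are realized by elements of $G(X)$ supported away from $\Theta'$ and $\Theta$ respectively. Both lie in $\cF$ by \eqref{eq:crit}.

\medskip\noindent\emph{Step 4. Absorbing what remains into $N$.}
Put $h=e_1^{-1}g\in G(\Int P')$. It fixes $H$ pointwise, and $h(A_i)=e_1^{-1}(\alpha_i)\subset B_i^\circ$. Choose a thinner regular neighbourhood $C_i$ of $H_i\cup A_i$ in $P'$ with $C_i\cup h(C_i)\subset B_i^\circ$. Compressing the cube onto its lower half gives a homeomorphism $c_i:P'\to B_i$ which is the identity on $C_i\cup h(C_i)$.

The map $c_ihc_i^{-1}$ extends by the identity to a homeomorphism supported in $B_i$, and it agrees with $h$ on $C_i$. The closure of $B_i\setminus C_i$ is a connected manifold. So (C) gives $h'\in G(\bigcup B_i)$ with $h'=h$ on $\bigcup C_i$.

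The element $h''=(h')^{-1}h$ is the identity on $\bigcup C_i$ and outside $P'$. Hence $h''\in\cF$ by \eqref{eq:crit}. By \eqref{eq:retract}, the element $v=\sigma h'\sigma^{-1}$ belongs to $G_K\cap G(N)$. We have $h'=\sigma^{-1}v\sigma$, and therefore
\[ e=u\,g\,h^{-1}=u\,g\,(h'')^{-1}\,\sigma^{-1}\,v^{-1}\,\sigma. \]
Here $g$ accounts for two elements of $\cF$, and $(h'')^{-1}$, $\sigma^{-1}$, $\sigma$ for three more. This is a word of the required form.

\subsection{Proofs of Lemmas \ref{lemma:frag} and \ref{lemma:lusin}}\label{sec:classical}

\begin{proof}[Proof of Lemma \ref{lemma:frag}]
We first need a controlled form of (OU). Let $\nu_m$ be good measures of mass $\lambda(S)$ on a box $S$, with $\nu_m(R)\to\lambda(R)$ for every box $R\subset S$. We claim that $\nu_m=(c_m)_*\lambda$ for homeomorphisms $c_m\to\id$ of $S$ fixing the boundary.

Cut $S$ into a grid of boxes of diameter less than $\delta$ whose walls are null for all $\nu_m$. Order them as $R_1,R_2,\ldots$ so that consecutive boxes share a face. Let $\nu_m'$ have constant density on each $R_j$, and give $R_1\cup\dots\cup R_j$ the same mass as $\lambda$ does for odd $j$, and the same mass as $\nu_m$ does for even $j$. The densities are positive for large $m$.

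Apply (OU) in the boxes $R_1$, $R_2\cup R_3,\ldots$ to carry $\lambda$ to $\nu'_m$. Then apply it in $R_1\cup R_2$, $R_3\cup R_4,\ldots$ to carry $\nu_m'$ to $\nu_m$. The composition moves points by at most $4\delta$. Letting $\delta\to0$ slowly with $m$ proves the claim.

Next let $g_m\to\id$ in $G(P)$, where $P=I\times P_\perp$ is a box and $I$ is an interval. Divide $I$ into short intervals by interior points $t_j$, and let $s$ be a quarter of the smallest of their lengths. Let $P_\perp^+$ be an arbitrarily slight enlargement of $P_\perp$, and put $S_j=[t_j-s,t_j+s]\times P_\perp^+$.

Apply (EK), taking for $D$ the set of points whose last $n-1$ coordinates lie outside the interior of a box strictly between $P_\perp$ and $P^+_\perp$. We get homeomorphisms $\psi_{m,j}\to\id$, supported in $\Int S_j$, which agree with $g_m$ on the whole slab $|x_1-t_j|\leqslant s/2$.

Consider the two boxes $S_j^\pm=S_j\cap\{\pm(x_1-t_j)\geqslant s/4\}$. The maps $\psi_{m,j}$ and $g_m$ agree on the hyperplanes $x_1=t_j\pm s/4$, so they send the half-spaces bounded by these hyperplanes to the same sets. Since $g_m$ preserves measure, $\psi_{m,j}^*\lambda$ is a good measure of mass $\lambda(S_j^\pm)$ on $S_j^\pm$. It equals $\lambda$ outside these two boxes.

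Correcting $\psi_{m,j}$ by the claim on each $S_j^\pm$, we get $u_m\to\id$ in $G(\bigcup S_j)$ with $u_m=g_m$ on the slabs $|x_1-t_j|\leqslant s/4$. Then $u_m^{-1}g_m\to\id$ is supported in the disjoint boxes lying between these slabs. So $g_m$ is a product of two sequences converging to the identity, each supported in a fixed box family whose boxes are short in the direction $x_1$.

Start with $P=Q$ and repeat this in the directions $x_2,\ldots,x_n$, in every box obtained so far. Make the enlargements small enough that boxes of the same family stay disjoint and inside $\Int Q_1$. We end with $2^n$ families of mesh less than $\rho$, and they do not depend on the sequence.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:lusin}]
Let $\cP$ be a finite partition of $P$ into boxes $P_i$. Approximate the sets $T(P_i)$ in measure by disjoint finite unions of round balls, of total volume slightly less than $\lambda(P_i)$. By (B) there is $h\in G(P)$ for which all the sets $h(P_i)\triangle T(P_i)$ have arbitrarily small measure. Redefine $h^{-1}T$ on the set of points which it takes out of their box. We find that $T=hT'$ outside a set of arbitrarily small measure, where $T'\in\Aut(P)$ preserves every box of $\cP$. Applying this to $T^{-1}$ gives the same statement with $T'h$ in place of $hT'$.

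Iterate inside the boxes, factoring alternately on the left and on the right, with errors of total measure less than $\delta$. We obtain successively finer partitions $\cP_k$, elements $a_k,b_k\in G(P)$, and automorphisms $T_k$ preserving the boxes of $\cP_k$. They satisfy $T=a_kT_kb_k$ for all $k$, outside one set of measure less than $\delta$.

Choose $\cP_{k+1}$ so fine that its boxes, and their images under $a_k$ and $b_k^{-1}$, have diameter less than $2^{-k}$. Each of $a_k,b_k$ changes only at every second step, by a factor preserving the boxes of the current partition. So $a_k^{\pm1}$ and $b_k^{\pm1}$ converge uniformly, while $T_k\to\id$ uniformly almost everywhere. The element $h=(\lim a_k)(\lim b_k)$ is as required.
\end{proof}

\subsection{Proof of Lemma \ref{lemma:central}}\label{sec:central}

We first bound the number of commutators needed when there is room. Let $\Delta$ be a closed round ball centred at the origin. By (F), every element of $G(\frac12\Delta)$ is a product of commutators of elements of $G(\Delta)$. The elements of $G(\frac12\Delta)$ for which a given number of commutators suffices form a symmetric analytic set, and one of these sets is not meagre.

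By (P) there are $k$ and $\delta>0$ such that every element of $G(\delta\Delta)$ is a product of $k$ commutators in $G(\Delta)$. By scaling, $k$ and $\delta$ do not depend on the radius of $\Delta$. Put $L=2\delta^{-n}$, and discard the finitely many $j$ with $2^{-j}L\geqslant1$.

Let $U$ be a component of $U_j$ meeting $B_j$, and put $B=B_j\cap U$. Then
\begin{equation}\label{eq:room}
2^jL\,\lambda(B)<\lambda(U).
\end{equation}
By (B), $U$ contains a smooth ball $\gamma(\Delta)$ of volume $L\lambda(B)$, where $\Delta$ is round and $\gamma\in G(\R^n)$. The set $\gamma(\delta\Delta)$ has volume $2\lambda(B)$, so Lemma \ref{lemma:move} gives $g\in G(U)$ with $g(B)\subset\gamma(\delta\Delta)$. Thus $f_j|_U$ is a product of $k$ commutators of elements supported in the cell $D=g^{-1}\gamma(\Delta)\subset U$.

By \eqref{eq:room} and (B), $U$ contains $2^j$ disjoint smooth balls of volume greater than $\lambda(D)$. By Lemma \ref{lemma:move}, $D$ can be moved into any one of them by an element of $G(U)$.

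Do this in all components at once. We obtain a compact set $D_j\subset U_j$, elements $a_{j,i},b_{j,i}\in G(D_j)$ with
\[ f_j=\prod_{i=1}^k[a_{j,i},b_{j,i}], \]
and elements $g_{j,s}\in G(U_j)$, indexed by $s\in\{0,1\}^j$, for which the sets $g_{j,s}(D_j)$ are pairwise disjoint.

Now assemble all the scales. For $1\leqslant i\leqslant k$ and $t\in\{0,1\}^{\mathbb N}$ define elements of $G(Q_2)$ by
\[ a_i=\prod_ja_{j,i},\qquad b_i=\prod_jb_{j,i},\qquad g_t=\prod_jg_{j,(t_1,\ldots,t_j)}. \]
Suppose that $t$ and $t'$ first differ in position $p$, and put $w=g_t^{-1}g_{t'}$. For $j<p$ the map $w$ is the identity on $U_j$. For $j\geqslant p$ it preserves $U_j$ and displaces $D_j$. In the latter case the restriction of $wa_i^{-1}w^{-1}$ to $U_j$ commutes with $a_{j,i}$ and $b_{j,i}$. Hence $[[a_i,w],b_i]$ equals $[a_{j,i},b_{j,i}]$ on $U_j$ for $j\geqslant p$, and is the identity elsewhere. Consequently
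\begin{equation}\label{eq:word}
\prod_{j\geqslant p}f_j=\prod_{i=1}^k[[a_i,w],b_i].
\end{equation}
Moreover,
\[ [[a,w],b]=(awa^{-1})\cdot w^{-1}\cdot(bwb^{-1})\cdot\big((ba)w^{-1}(ba)^{-1}\big). \]
So the length of \eqref{eq:word} is at most $\ell'(w)$, where
\[ \ell'=\sum_{i=1}^k\big(\ell^{a_i}+\ell+\ell^{b_i}+\ell^{b_ia_i}\big). \]
The function $\ell'$ is a separable length function, and it does not depend on $p$, $t$ or $t'$.

Let $r>0$. By separability, $\{0,1\}^{\mathbb N}$ is covered by countably many sets on each of which $\ell'(g_t^{-1}g_{t'})<r$ for all $t,t'$. By Baire's theorem one of these sets is dense in a cylinder. For every sufficiently large $p$ it therefore contains two sequences that first differ in position $p$. By \eqref{eq:word}, $\ell(\prod_{j\geqslant p}f_j)<r$ for all such $p$, and the lemma follows.

\subsection{Additional remarks}

\subsubsection{The role of the dimension}

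The hypothesis $n\geqslant3$ enters the proof of Theorem \ref{thm:local} in two essential ways. Lemma \ref{lemma:central} uses the perfectness of the group of a ball, which fails for the disc \cite{CHS}. Lemma \ref{lemma:five} uses that arcs do not separate and can be disentangled. We do not know whether every discontinuity in dimension two is accounted for by the abelianization.

\subsubsection{The role of the mass flow}

When $n\geqslant3$ and $H_1(M;\R)\neq0$, Theorem \ref{thm:main} still shows that every homomorphism from $\Homeo(M,\mu)$ to a separable group is continuous on $\cK(M,\mu)$. Thus the only obstruction to automatic continuity in these dimensions is the finite-dimensional one exhibited in the proof of Corollary \ref{cor:class}.

\end{document}
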